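\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}
\title[Higher terms in the Weyl formula]{Higher terms in the Weyl formula for ellipsoids}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Dirichlet eigenvalue counting function of almost every ellipsoid in $\mathbb R^d$, $d\ge100$, agrees with the polynomial predicted by the heat invariants up to a remainder of size $O(\mu^{0.999d})$. No smoothing in $\mu$ is involved. For $d>2000$ the Weyl formula therefore has a third term, given by the total mean curvature, and the number of terms grows linearly with $d$. To our knowledge no smooth domain with a third term was known in any dimension. We label the eigenvalues by lattice points and reduce the problem to an exponential sum. This sum is estimated on average over the semi-axes, by means of deformations of the ellipsoid which fix an eigenvalue to all orders.
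\end{abstract}

\maketitle

\section{Introduction}

Consider a bounded domain $D\subset\mathbb R^d$ with smooth boundary, its Dirichlet eigenvalues $0<\mu_1^2<\mu_2^2\le\cdots$, and the counting function
\[
\mathscr N_D(\mu)=\#\{n\in\mathbb N:\mu_n\le\mu\}.
\]
As $t\to0$ the heat trace $\sum_ne^{-t\mu_n^2}$ has a complete expansion $\sum_{j\ge0}h_jt^{(j-d)/2}$, whose coefficients are integrals of local geometric quantities \cite{MS,BG}. Inverting the Laplace transform formally suggests that
\begin{equation}\label{formal}
\mathscr N_D(\mu)\approx c_0\mu^d+c_1\mu^{d-1}+c_2\mu^{d-2}+\cdots,\qquad c_j=\frac{h_j}{\Gamma(1+\frac{d-j}2)}.
\end{equation}
If $\omega_d$ is the volume of the unit ball and $\kappa_i$ are the principal curvatures, then
\[
c_0=\frac{\omega_d|D|}{(2\pi)^d},\qquad
c_1=-\frac{\omega_{d-1}|\partial D|}{4(2\pi)^{d-1}},\qquad
c_2=\frac{\int_{\partial D}(\kappa_1+\dots+\kappa_{d-1})}{3(4\pi)^{d/2}\,\Gamma(d/2)}.
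\]
The first term of \eqref{formal} is Weyl's law. The second was conjectured by H.~Weyl and proved by V.~Ivrii \cite{Ivrii} when the periodic billiard trajectories have measure zero, as they do in convex domains with analytic boundary (see \cite{SV}). The curvature term has been used in physics since the work of R.~Balian and C.~Bloch \cite{BB}, but it is justified only after $\mathscr N_D$ has been smoothed. This leaves a basic question: \emph{is there a smooth domain whose counting function itself has a third term?}

What is known about the remainder
\[
\mathscr R_D(\mu)=\mathscr N_D(\mu)-c_0\mu^d-c_1\mu^{d-1}
\]
points mostly the other way. V.~Lazutkin and D.~Terman \cite{LT} showed that no bound $O(\mu^\kappa)$ with $\kappa<1$ holds for all convex planar domains. S.~Eswarathasan, I.~Polterovich and J.~Toth \cite{EPT} proved that $\mathscr R_D(\mu)\ne o(\mu^{d-3/2})$ for ellipses and for balls of every dimension, so these domains have no third term.

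The strongest upper bounds come from separating variables and comparing eigenvalues with lattice points. In this way N.~Kuznetsov and B.~Fedosov \cite{KF} and Y.~Colin de Verdi\`ere \cite{CdV} obtained $O(\mu^{2/3})$ for disks, and Kuznetsov \cite{Kuz} treated other separable planar domains. J.~Guo, W.~M\"uller, W.~Wang and Z.~Wang \cite{GMWW} matched the eigenvalues of an annulus with lattice points translated by varying amounts, and reached Huxley's exponent $131/208$ for disks and certain annuli. For balls and spherical shells the method gives $O(\mu^{d-2+\theta})$ with $0.62<\theta\le2/3$ \cite{Guo,GJWY}. We know of no smooth domain for which even $\mathscr R_D(\mu)=O(\mu^{d-2})$ has been proved.

We carry the lattice point approach over to the ellipsoids
\[
\mathscr E_a=\Big\{x\in\mathbb R^d:\frac{x_1^2}{a_1}+\dots+\frac{x_d^2}{a_d}<1\Big\}
\]
and answer the question affirmatively.

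\begin{theorem}\label{main}
Let $d\ge100$. For almost every $a\in(0,\infty)^d$,
\[
\mathscr N_{\mathscr E_a}(\mu)=\sum_{0\le j<d/1000}c_j\mu^{d-j}+O_a\big(\mu^{0.999d}\big)\qquad(\mu\to\infty),
\]
where $c_j=c_j(\mathscr E_a)$ are the coefficients in \eqref{formal}.
\end{theorem}

Thus any prescribed number of terms of \eqref{formal} is valid for some strictly convex domain with analytic boundary. For $d>2000$ the remainder is $o(\mu^{d-2})$, while the main term increases by $\asymp\delta\mu^{d-2}$ when $\mu^2$ increases by a fixed $\delta>0$. This gives the following.

\begin{corollary}
If $d>2000$, then for almost every $a$
\[
\mathscr N_{\mathscr E_a}(\mu)=c_0\mu^d+c_1\mu^{d-1}+c_2\mu^{d-2}+o(\mu^{d-2})
\]
with $c_2>0$, and the gaps $\mu_{n+1}^2-\mu_n^2$ tend to zero.
\end{corollary}

\begin{remark}
Some restriction on the dimension and on the axes is necessary for a third term, by \cite{EPT}. We have not optimized the constants, and our argument does not name a particular ellipsoid for which the theorem holds.

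For rectangular boxes, where the higher terms come from the edges, an analogous result follows from V.~Jarn\'ik's theorem \cite{Jarnik} on lattice points in almost all ellipsoids; see also \cite{BeG}. We take the idea of averaging over the axes from that work and from \cite{PT}. There the eigenvalues are explicit linear functions of the parameters, which is not the case here.
\end{remark}

\begin{remark}
As in \cite{CdV,GMWW}, we attach to every eigenvalue a lattice point, which differs by a small translation from a vector of action integrals (Section \ref{zeros}). In \cite{GMWW} the translation is followed through the one transition region with the help of Airy functions. An ellipsoid has many transition regions, which intersect one another, and we would need the translation to a very high order.

We avoid computing it. In Section \ref{deform} we construct deformations of the ellipsoid which act on each separated equation as a change of variable, up to negligible errors. They preserve the eigenvalue whatever happens in the transition regions. As a function of $a$, each term of our exponential sum can then oscillate only in directions conormal to these deformations. For most pairs of lattice points the two sets of directions are disjoint, and this orthogonality gives a saving proportional to $d$ (Section \ref{sums}).

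Section \ref{deform} uses the classical action of vector fields on second order equations (see \cite{LP}). To leading order our deformations are period preserving flows of the kind known in soliton theory \cite{GS}.
\end{remark}

\emph{Notations:} We may assume that $a$ lies in $\mathcal A=\{0<a_1<\dots<a_d\}$, and we put $a_0=0$. We fix a compact set $\mathcal A_0\subset\mathcal A$ and keep $a$ in a small neighborhood of it. The constants in $O$, $\ll$, $\asymp$ and the small constants $c>0$ may depend on $d$ and $\mathcal A_0$. Exponents $C$ depend only on $d$. Given a large parameter $\Lambda$, we set
\[
\gamma=\Lambda^{-1/28},\qquad \varepsilon=\gamma^{15},\qquad u=\lfloor(d-1)/15\rfloor.
\]
A quantity is \emph{negligible} if it is $O_N(\Lambda^{-N})$ for every $N$. Polynomials are identified with their coefficient vectors.

\section{Zeros of ellipsoidal wave functions}\label{zeros}

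Let $A(s)=\prod_{l=1}^d(a_l-s)$ and $I_j=(a_j,a_{j+1})$ for $0\le j\le d-1$. The ellipsoidal coordinates of $x\in\mathscr E_a$ are the roots $s_j\in \overline{I_j}$ of $\sum_lx_l^2/(a_l-s)=1$. In these coordinates
\[
\Delta=\sum_{j=0}^{d-1}\frac{4A(s_j)\partial_{s_j}^2+2A'(s_j)\partial_{s_j}}{\prod_{i\ne j}(s_i-s_j)},
\]
and separation of variables leads to the equation
\begin{equation}\label{ode}
4AE''+2A'E'+PE=0,
\end{equation}
where $P$ is a real polynomial of degree at most $d-1$.

We use Klein's oscillation theorem and the associated expansion theorem in the following classical form (see \cite[Chapters 3 and 6]{Volkmer}). For every \emph{label} $\nu=(\sigma,k)\in\{0,1\}^d\times\mathbb Z_{\ge0}^d$ there is exactly one $P=P_\nu$ for which \eqref{ode} has on each $I_j$ a real solution $E_j\not\equiv0$ such that
\begin{itemize}
\item $E_j$ has exactly $k_j$ zeros in $I_j$;
\item $E_0(0)=0$, and $|s-a_l|^{-\sigma_l/2}E_j(s)$ is analytic at each endpoint $a_l\ne0$ of $I_j$.
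\end{itemize}
The products $\prod_jE_j(s_j)$, extended with parity $\sigma_l$ in $x_l$, form an orthogonal basis of Dirichlet eigenfunctions. The eigenvalue $\mu_\nu^2=\mu_\nu(a)^2$ is the coefficient of $(-s)^{d-1}$ in $P_\nu$.

In the variable $\tau=\int ds/(2\sqrt{|A|})$, which runs over an interval of length $\asymp1$, the problem on $I_j$ becomes the regular Sturm--Liouville problem
\begin{equation}\label{SL}
\partial_\tau^2E_j+q_jE_j=0,\qquad q_j=(-1)^jP,
\end{equation}
with a Dirichlet or Neumann condition at each end. We normalize $E_j$ so that $d\varpi_j=E_j^2\,d\tau$ is a probability measure on $I_j$.

For $\alpha\in\mathbb R^{d-1}$ write $f_\alpha(s)=\prod_{i=1}^{d-1}(\alpha_i-s)$, and define the convex polytope
\[
\Pi(a)=\{\alpha:\ \alpha_1<\dots<\alpha_{d-1},\ \ a_{i-1}<\alpha_i<a_{i+1}\text{ for all }i\}.
\]

\begin{lemma}\label{interlace}
We have $P_\nu=\mu_\nu^2f_\nu$, where $f_\nu=f_{\alpha^\nu}$ for some $\alpha^\nu\in\Pi(a)$.
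\end{lemma}

\begin{proof}
By \eqref{SL}, $\int q_jE_j^2\,d\tau=\int(\partial_\tau E_j)^2d\tau\ge0$. Since $P\not\equiv0$, there is a point $t_j\in I_j$ with $(-1)^jP(t_j)>0$. Hence $P$ has a root in each of the $d-1$ intervals $(t_{i-1},t_i)$.
\end{proof}

The lattice point $k$ is related to the eigenvalue through the action integrals
\[
G_j(\alpha)=\frac1{2\pi}\int_{I_j}\Big(\frac{f_\alpha(s)}{A(s)}\Big)_+^{1/2}ds.
\]

\begin{lemma}\label{lattice}
If $\mu_\nu\le4\Lambda$, then $k_j=\mu_\nu G_j(\alpha^\nu)+O(\log\Lambda)$ for all $j$.
\end{lemma}

\begin{proof}
Lemma \ref{interlace} gives $q_j\ll\Lambda^2$. Divide $I_j$ into $O(1)$ intervals on each of which $q_j$ is monotone and either $q_j\le1$ or $q_j\ge1$. An interval of the first kind contains $O(1)$ zeros, by Sturm's comparison theorem. On an interval of the second kind, the angle $\vartheta$ defined by $\tan\vartheta=\sqrt{q_j}\,E_j/\partial_\tau E_j$ satisfies
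\[
\partial_\tau\vartheta=\sqrt{q_j}+\tfrac14(\partial_\tau\log q_j)\sin2\vartheta .
\]
Therefore $k_j=\pi^{-1}\int(q_j)_+^{1/2}d\tau+O(\log\Lambda)$, which is the assertion.
\end{proof}

\begin{corollary}\label{count}
For fixed $a$, the number of labels with $\mu_\nu\le4\Lambda$ and with $\alpha^\nu$ in a given cube of side $\varepsilon$ is $O(\Lambda^d\varepsilon^{d-1}\log^d\Lambda)$.
\end{corollary}

\begin{proof}
Moving $\alpha_i$ by at most $\varepsilon$ changes $G_j$ by
\[
\ll\int_{I_j}\frac{\varepsilon\,ds}{|A(s)|^{1/2}(\varepsilon+|s-\alpha_i|)^{1/2}}\ll\varepsilon\log\Lambda .
\]
By Lemma \ref{lattice}, the lattice points $k$ in question lie within $O(\Lambda\varepsilon\log\Lambda)$ of a segment of length $O(\Lambda)$. Since $\Lambda\varepsilon\ge1$, the bound follows.
\end{proof}

\section{Deformations that fix an eigenvalue}\label{deform}

Write $P=\mu^2f$ and $\mu=\Lambda m$, where $f$ has leading term $(-s)^{d-1}$. We use $(a,m,f)\in\mathbb R^{2d}$ as coordinates on the space of equations \eqref{ode}. Each label defines a graph
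\[
M_\nu=\{(a,\mu_\nu(a)/\Lambda,f_\nu(a))\},
\]
and we only consider its points with $1/8\le m\le 5$.

The substitution $w=|A|^{1/4}E$ turns \eqref{ode} into $w''+Qw=0$, where
\begin{equation}\label{Q}
Q=\frac{\mu^2f}{4A}+Q_A,\qquad Q_A=-\Big(\frac{A'}{4A}\Big)'-\Big(\frac{A'}{4A}\Big)^2 .
\end{equation}
In partial fractions,
\begin{equation}\label{pf}
Q(s)=\sum_{l=1}^d\Big(\frac{3/16}{(s-a_l)^2}+\frac{b_l}{s-a_l}\Big),\qquad\mu^2=-4\sum_{l=1}^db_l .
\end{equation}
Here $b_l-\mu^2f(a_l)/(4A'(a_l))$ depends only on $a$. So $(a,b/\Lambda^2)$ is another system of coordinates, and the transition maps are analytic with bounds independent of $\Lambda$. A tangent vector $v=(\dot a,\dot b)$ changes $Q$ by
\[
\dot Q=\sum_{l}\Big(\frac{3\dot a_l/8}{(s-a_l)^3}+\frac{b_l\dot a_l}{(s-a_l)^2}+\frac{\dot b_l}{s-a_l}\Big).
\]
An infinitesimal change of variable $\zeta(s)\partial_s$ changes $Q$ by
\[
\mathcal D\zeta=\zeta Q'+2\zeta'Q+\tfrac12\zeta'''.
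\]
If $\zeta$ is smooth near $a_l$, Taylor's formula gives
\begin{equation}\label{poles}
\mathcal D\zeta=-\frac{3\zeta(a_l)/8}{(s-a_l)^3}-\frac{b_l\zeta(a_l)}{(s-a_l)^2}+\frac{b_l\zeta'(a_l)+\frac3{16}\zeta''(a_l)}{s-a_l}+O(1).
\end{equation}

Fix a point of $M_\nu$ and let $w_j=|A|^{1/4}E_j$. Given $v$, choose $\zeta\in C^\infty(\overline{I_j})$ with $\zeta(a_l)=-\dot a_l$ at both endpoints, where $\dot a_0=0$. Put
\[
\ell_j(v)=\int_{I_j}(\dot Q-\mathcal D\zeta)\,w_j^2\,ds .
\]
The integral converges, because $\dot Q-\mathcal D\zeta=O(1/|A|)$ by \eqref{poles} and $w_j^2\,ds=2|A|\,d\varpi_j$.

\begin{lemma}\label{tangent}
The number $\ell_j(v)$ does not depend on the choice of $\zeta$. The graph $M_\nu$ is smooth and has slope $O(\Lambda^C)$. Every vector $v$ lies within $O(\Lambda^C\max_j|\ell_j(v)|)$ of the tangent space of $M_\nu$.
\end{lemma}

\begin{proof}
From \eqref{SL} we get $\|\partial_\tau E_j\|_2\ll\Lambda$, and hence
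\begin{equation}\label{sup}
\sup E_j^2\ll\Lambda .
\end{equation}
So at least half of the mass of $\varpi_j$ lies at distance $\gg\Lambda^{-2}$ from the endpoints of $I_j$. It follows that
\begin{equation}\label{vdm}
\det\Big(\int s^n\,d\varpi_j\Big)_{0\le j,n<d}=\int\prod_{i<j}(s_j-s_i)\prod_jd\varpi_j(s_j)\gg\Lambda^{-2d}.
\end{equation}
The $(k_j+1)$st eigenvalue of $-\partial_\tau^2-q_j$ is simple and smooth in $(a,P)$, and its derivative in the direction $\dot P$ is $\pm\int\dot P\,d\varpi_j$. The common zero set of these $d$ eigenvalues is $M_\nu$. By \eqref{vdm} and the implicit function theorem, $M_\nu$ is a smooth graph.

Now let $v$ be tangent to $M_\nu$. Write $w=w_j$, and let $\dot w$ be its derivative along $v$. Then $\dot w''+Q\dot w=-\dot Qw$. A direct computation shows that $h=\zeta w'-\frac12\zeta'w$ satisfies $h''+Qh=-(\mathcal D\zeta)w$. Hence $y=\dot w-h$ satisfies
\[
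(y'w-yw')'=-(\dot Q-\mathcal D\zeta)w^2 .
\]
Near an endpoint $a_l\ne0$, the function $w$ is $|s-a_l|^{p}$ times a smooth nonvanishing function of $s$ and the parameters, with $p\in\{1/4,3/4\}$. Both $\dot w/w$ and $h/w$ are therefore equal to $-p\dot a_l/(s-a_l)$ plus a smooth function. So $y'w-yw'=w^2(y/w)'$ tends to zero at $a_l$. At the endpoint $0$ we have $w=y=0$. Thus $\ell_j(v)=0$ for every admissible $\zeta$. The special case $v=0$ proves that $\ell_j$ is independent of $\zeta$.

Choosing $\zeta$ affine, we see that $\ell_j$ is a linear form of norm $O(\Lambda^2)$. If $\dot a=0$, then $\ell_j(v)=\pm\frac12\int\dot P\,d\varpi_j$. By \eqref{vdm}, the restriction of $(\ell_j)_j$ to $\{\dot a=0\}$ has an inverse of norm $O(\Lambda^C)$. So the tangent space is exactly the common kernel of the $\ell_j$, and both estimates follow.
\end{proof}

Let $\alpha\in\Pi(a)$ and $1\le j\le d-2$. The part of $I_j$ where $f_\alpha/A>0$ is the interval
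\[
W_j=\big(\max(a_j,\alpha_j),\ \min(a_{j+1},\alpha_{j+1})\big).
\]
We call $\alpha$ \emph{$j$-regular} if the four numbers $a_j,a_{j+1},\alpha_j,\alpha_{j+1}$ are at least $\gamma$ apart from each other. In that case $|W_j|\ge\gamma$, the endpoints of $W_j$ are simple zeros of $f_\alpha A$, and all its other zeros are at distance at least $\gamma$ from $W_j$.

For $g\in\mathbb R^d$ define a polynomial $R_g$ of degree at most $d-1$ by
\[
\sum_{l=1}^dg_l\Big(\frac1{s-a_l}-\frac1s\Big)=\frac{R_g(s)}{sA(s)}.
\]
Since $R_g(a_l)=g_la_lA'(a_l)$, we have $|R_g|\asymp|g|$. For $j$-regular $\alpha$ put
\begin{equation}\label{Phi}
\Phi_j(g,\alpha)=\int_{W_j}\frac{R_g(s)\,ds}{s\sqrt{|f_\alpha(s)A(s)|}} .
\end{equation}

\begin{proposition}\label{field}
Let $\alpha^\circ\in\Pi(a^\circ)$ be $j$-regular, let $f^\circ=f_{\alpha^\circ}$, and let $N\ge1$. On the complex domain
\[
\mathcal U=\big\{|a-a^\circ|+|f-f^\circ|<c\gamma^3,\ \operatorname{dist}(m,[1/4,4])<1/8\big\}
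\]
there is a holomorphic vector field $X$, real at real points, with the following properties. The implied constants may depend on $N$.
\begin{enumerate}
\item We have $|X|\ll\gamma^{-3}$ and $Xm=O(\Lambda^{-N})$.
\item For every $\nu$ and at every point of $M_\nu\cap\mathcal U$, the vector $X$ lies within $O(\Lambda^{-N})$ of the tangent space of $M_\nu$.
\item If $|a-a^\circ|+|f-f^\circ|\ll\varepsilon$, then for all $g\in\mathbb R^d$
\[
X(g\cdot a)=\pm\pi^{-1}\Phi_j(g,\alpha^\circ)+O(\gamma^{10}|g|),
\]
where $\Phi_j$ is formed with $a^\circ$.
\end{enumerate}
\end{proposition}

\begin{proof}
It suffices to obtain the errors $O(\Lambda^{C-N})$ in (1) and (2), and then to increase $N$. Let $W$ be the interval $W_j$ belonging to $(a^\circ,\alpha^\circ)$. Put
\[
\mathcal O=\{s\in\mathbb C:\gamma/4<\operatorname{dist}(s,W)<3\gamma/4\},\qquad
\Gamma=\{s:\operatorname{dist}(s,W)=\gamma/2\}.
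\]
Lemma \ref{WKB} provides a function $\chi$, holomorphic on $\mathcal O\times\mathcal U$ and real at real points, such that
\begin{equation}\label{chi}
\chi=(-A/f)^{1/2}\big(1+O(\Lambda^{-1})\big)\ll\gamma^{-3/2},\qquad\mathcal D\chi=O(\Lambda^{-N}).
\end{equation}
For $z\notin\Gamma$ set
\[
\xi(z)=\frac1{2\pi i}\oint_\Gamma\chi(s)\Big(\frac1{s-z}-\frac1s\Big)ds .
\]
Then $\xi(0)=0$. If $\operatorname{dist}(z,\Gamma)\gg\gamma$, then
\[
\xi^{(n)}(z)\ll\gamma^{-3/2-n}\log(1/\gamma)\ll\gamma^{-2-n}.
\]
Define $X=(\dot a,\dot b)$ by
\[
\dot a_l=-\xi(a_l),\qquad\dot b_l=b_l\xi'(a_l)+\tfrac3{16}\xi''(a_l).
\]
This field is real at real points. We have $\dot a\ll\gamma^{-2}$ and $\dot b\ll\Lambda^2\gamma^{-3}$, so $|X|\ll\gamma^{-3}$.

By \eqref{poles}, the function $\mathcal D\xi-\dot Q$ has no poles. It is holomorphic off $\Gamma$ and vanishes at infinity. Since $\xi$ jumps by $\chi$ across $\Gamma$, it jumps by $\mathcal D\chi$. Liouville's theorem gives
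\begin{equation}\label{jump}
(\mathcal D\xi-\dot Q)(z)=\frac1{2\pi i}\oint_\Gamma\frac{\mathcal D\chi(s)}{s-z}\,ds .
\end{equation}
At infinity $\mathcal D\xi=O(z^{-2})$. Comparing the coefficients of $1/z$ in \eqref{jump} yields $\sum_l\dot b_l=O(\Lambda^{-N})$. In view of \eqref{pf}, this proves (1).

For (2) we estimate $\ell_i(X)$ for $0\le i\le d-1$. Let $J_\pm$ be the real intervals of length $\gamma/4$ centered at the two points of $\Gamma\cap\mathbb R$. Let $\zeta$ be $\xi$ times a smooth cutoff at scale $\gamma$, which vanishes near these two points and equals $1$ outside $J_+\cup J_-$. This $\zeta$ is admissible on every $I_i$. Outside $J_\pm$ we have $\dot Q-\mathcal D\zeta\ll\gamma^{-1}\Lambda^{-N}$ by \eqref{jump}, and on $J_\pm$ we have $\dot Q-\mathcal D\zeta\ll\Lambda^C$.

Each of $J_\pm$ is the middle half of a component of $\mathcal O\cap\mathbb R$. This component lies in a single $I_i$, and on it $f/A<0$ and $|f|\gg\gamma^3$ (see \eqref{size}). Hence \eqref{SL} gives $\partial_\tau^2(E_i^2)\ge c\Lambda^2\gamma^3E_i^2$ there. Since $d\tau/ds\gg1$, the maximum principle and \eqref{sup} show that
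\[
E_i^2\ll\Lambda\exp(-c\Lambda\gamma^{5/2})\qquad\text{on }J_\pm .
\]
This is negligible. So $\ell_i(X)\ll\Lambda^{1-N}$ for all $i$, and (2) follows from Lemma \ref{tangent}.

Finally,
\[
X(g\cdot a)=-\frac1{2\pi i}\oint_\Gamma\frac{\chi(s)R_g(s)}{sA(s)}\,ds
\]
is $O(\gamma^{-2}|g|)$ on $\mathcal U$. By Cauchy's estimate, replacing $(a,f)$ with $(a^\circ,f^\circ)$ changes it by $O(\varepsilon\gamma^{-5}|g|)=O(\gamma^{10}|g|)$. Replacing $\chi$ with $(-A/f)^{1/2}$ changes it by $O(\Lambda^{-1}\gamma^{-2}|g|)$. We can then contract $\Gamma$ onto the two sides of $W$, which gives (3).
\end{proof}

\section{Spectrum counting to lattice sums}

We need the theorem of Ivrii \cite{Ivrii} on the singularity of the wave trace at time zero; see also \cite{Melrose}. It states that for every bounded smooth domain $D$ there is a $t_0>0$ with the following property. If $\widehat\rho\in C_c^\infty(-2t_0,2t_0)$ equals $1$ on $[-t_0,t_0]$, then $\rho*d\mathscr N_D$ has a complete asymptotic expansion in the powers $\mu^{d-1},\mu^{d-2},\dots$. No assumption on the billiard flow is required. Integration gives
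\begin{equation}\label{ivrii}
(\rho*\mathscr N_D)(\mu)=\mathscr W_D(\mu)+O(\mu),\qquad\mathscr W_D(\mu)=\sum_{j=0}^{d-2}c_j\mu^{d-j}.
\end{equation}
The coefficients are those of \eqref{formal}. Indeed, all moments of $\rho$ of positive order vanish, so convolution with $\rho$ does not change the expansion of the heat trace.

Fix $\eta\in C_c^\infty(1/4,4)$ with $\eta=1$ on $[1/2,3]$, and define the lattice sum
\[
S_\Lambda(t,a)=\sum_{\sigma\in\{0,1\}^d}\ \sum_{k\in\mathbb Z^d_{\ge0}}\eta\Big(\frac{\mu_{\sigma,k}(a)}\Lambda\Big)e^{it\mu_{\sigma,k}(a)} .
\]

\begin{proposition}\label{reduction}
For every $a\in\mathcal A$ there is a $t_0>0$ such that
\[
\sup_{\Lambda\le\mu\le2\Lambda}\big|\mathscr N_{\mathscr E_a}(\mu)-\mathscr W_{\mathscr E_a}(\mu)\big|\ll_a\Lambda+\int_{t_0}^{\Lambda^{2d}}|S_\Lambda(t,a)|\,\frac{dt}t .
\]
\end{proposition}

\begin{proof}
Write $\mathscr N=\mathscr N_{\mathscr E_a}$ and $T=\Lambda^{2d}$. Take a Schwartz function $\varrho\ge0$ of integral $1$ with $\operatorname{supp}\widehat\varrho\subset[-1,1]$, and let $\varrho_T(x)=T\varrho(Tx)$. Since $\mathscr N$ is increasing and grows polynomially,
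\begin{equation}\label{sandwich}
(\varrho_T*\mathscr N)(\mu-\Lambda^{-d})-O(1)\le\mathscr N(\mu)\le(\varrho_T*\mathscr N)(\mu+\Lambda^{-d})+O(1).
\end{equation}
The function $r(x)=\int_{-\infty}^x(\varrho_T-\rho)$ decreases rapidly, uniformly in $T$. So for $\Lambda-1\le\mu\le2\Lambda+1$,
\[
\big((\varrho_T-\rho)*\mathscr N\big)(\mu)=\sum_\nu r(\mu-\mu_\nu)
=\frac1{2\pi}\int\widehat r(t)e^{it\mu}S_\Lambda(-t,a)\,dt+O(1).
\]
Here $\widehat r(t)=(\widehat\varrho(t/T)-\widehat\rho(t))/(it)$. This is $O(1/T)$ for $|t|\le t_0$, is $O(1/|t|)$ for $|t|\ge t_0$, and vanishes for $|t|>T$. As $S_\Lambda\ll\Lambda^d$, the range $|t|\le t_0$ contributes $O(1)$. The assertion now follows from \eqref{ivrii} and \eqref{sandwich}.
\end{proof}

\section{Lattice sums and proof of Theorem \ref{main}}\label{sums}

\begin{theorem}\label{mean}
Let $d\ge100$ and $t_0>0$. Uniformly for $t_0\le t\le\Lambda^{2d}$,
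\[
\int_{\mathcal A_0}|S_\Lambda(t,a)|^2\,da\ll_{t_0}\Lambda^{2d-u/28}\log^{2d}\Lambda .
\]
\end{theorem}

\begin{proof}[Proof of Theorem \ref{main}]
Fix $t_0>0$. By Theorem \ref{mean}, the integral in Proposition \ref{reduction} has norm $O(\Lambda^{d-u/56}\log^{d+1}\Lambda)$ in $L^1(\mathcal A_0)$. By Markov's inequality and the Borel--Cantelli lemma, for almost every $a\in\mathcal A_0$ it is $O_a(\Lambda^{d-u/56}\log^{d+3}\Lambda)$ along $\Lambda=2^n$. Let $t_0$ run through a sequence tending to zero, and let $\mathcal A_0$ exhaust $\mathcal A$. Since
\[
\frac u{56}\ge\frac{d-15}{840}>\frac d{1000}\qquad(d\ge100),
\]
the theorem follows from Proposition \ref{reduction}.
\end{proof}

The saving in Theorem \ref{mean} comes from the next lemma. It says that a given direction $g$ is nearly conormal to all our deformations only for few $\alpha$.

\begin{lemma}\label{sublevel}
Fix $a$ and $g\ne0$. Let $Z(g)$ be the set of $\alpha\in\Pi(a)$ such that $|\Phi_j(g,\alpha)|\le\gamma^9|g|$ for every $j$ for which $\alpha$ is $j$-regular. Then $|Z(g)|\ll\gamma^u$, uniformly in $a$ and $g$.
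\end{lemma}

\begin{proof}
We may assume that $|g|=1$. Write $R=R_g$.

We first choose two sets of indices. The intervals $I_j$ with odd $j\le d-2$ have disjoint complex neighborhoods of some fixed width. There are at least $(d-2)/2$ of these neighborhoods, and at most $(d-1)/3$ of them contain three or more zeros of $R$, counted with multiplicity. So we can choose a set $U$ of $u$ odd indices whose neighborhoods contain at most two zeros each. Since $|R|\asymp1$, for $j\in U$ and $s\in I_j$ we have
\begin{equation}\label{Rlow}
|R(s)|\gg\prod|s-z|,
\end{equation}
where the product runs over these at most two zeros $z$.

There are at least $5u$ multiples of $3$ in $[1,d-1]$, and at most $2u$ of them lie in $\bigcup_{j\in U}[j-1,j+2]$. Let $V$ consist of $3u$ of the others. For $\alpha\in\Pi(a)$, the points $\alpha_i$ with $i\in V$ are at distance $\gg1$ from each other and from the intervals $I_j$ with $j\in U$.

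Fix $U'\subset U$ and let $n=|U'|$. Consider those $\alpha$ which are $j$-regular for $j\in U'$ but not for $j\in U\setminus U'$. Each failure confines $(\alpha_j,\alpha_{j+1})$ to a set of measure $O(\gamma)$. These pairs of coordinates are disjoint from each other and from $\alpha_V=(\alpha_i)_{i\in V}$. So we fix all coordinates outside $V$, and let $\alpha_V$ run over the resulting box. It suffices to show, for $n\ge1$, that
\begin{equation}\label{slice}
\big|\{\alpha_V:\ |\Phi_j|\le\gamma^9\text{ for all }j\in U'\}\big|\ll\gamma^n .
\end{equation}

Let $\omega(s)=s^{-1}|f_\alpha(s)A(s)|^{-1/2}$. On $W_j$, $j\in U'$, this weight changes only by bounded factors as $\alpha_V$ varies. Let $T_j$ be the value of $\int_{W_j}\omega$ at one point of the box. Since $|f_\alpha A|\ll|W_j|^2$ on $W_j$, we have $T_j\gg1$. The map $\Psi=(\Phi_j/T_j)_{j\in U'}$ has bounded second derivatives in $\alpha_V$, and
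\begin{equation}\label{dPsi}
\frac{\partial\Psi_j}{\partial\alpha_i}=\frac1{2T_j}\int_{W_j}\frac{R(s)\omega(s)}{s-\alpha_i}\,ds .
\end{equation}
We claim that its differential has everywhere a right inverse of norm $O(\gamma^{-4})$.

Let $R^*$ be the monic polynomial whose zeros, with multiplicity, are those of $R$ in $\bigcup_{j\in U'}I_j$. Its degree is at most $2n$. Let $f_V(s)=\prod_{i\in V}(s-\alpha_i)$. For every polynomial $p$ of degree less than $n$ we have $\deg(pR^*)<3u$, and hence
\[
\frac{p(s)R^*(s)}{f_V(s)}=\sum_{i\in V}\frac{v_i}{s-\alpha_i},\qquad|v|\ll|p| .
\]
The function $RR^*/f_V$ does not change sign on $W_j$. So by \eqref{dPsi},
\[
\partial_v\Psi_j=\pm\lambda_j\int p\,d\pi_j,\qquad
\lambda_j=\frac1{2T_j}\int_{W_j}\Big|\frac{RR^*}{f_V}\Big|\,\omega\,ds,
\]
with probability measures $\pi_j$ on $I_j$ that do not depend on $p$. These intervals are separated. The determinant identity in \eqref{vdm} therefore shows that $p\mapsto(\int p\,d\pi_j)_{j\in U'}$ has a bounded inverse.

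It remains to see that $\lambda_j\gg\gamma^4$. Write $W_j=(x,y)$. By regularity, on any subinterval of $W_j$ of length $\gamma$ the weight $\omega$ is comparable to a constant multiple of $((s-x)(y-s))^{-1/2}$. Hence a subinterval of length $\delta\gamma$ carries a proportion $O(\sqrt\delta)$ of the mass of $\omega$ on $W_j$. For a small fixed $\delta$, remove such intervals around the real parts of the zeros in \eqref{Rlow}. At least half of the mass remains, and on the remaining set $|RR^*|\gg\gamma^4$. This proves the claim.

Cover the box by cubes of side $c\gamma^4$. By the claim and the bound on the second derivatives, in each cube $\Psi$ multiplies distances by $\gg\gamma^4$ along all translates of some $n$-dimensional subspace. So the set where $|\Psi|\ll\gamma^9$ meets each translate in a set of diameter $O(\gamma^5)$. It thus fills a proportion $O(\gamma^n)$ of the cube, and \eqref{slice} follows.
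\end{proof}

\begin{proof}[Proof of Theorem \ref{mean}]
Take smooth partitions of unity $\{\psi_B(a)\}$ and $\{\psi_H(f)\}$, subordinate to boundedly overlapping cubes $B\subset\mathbb R^d$ and $H\subset\mathbb R^{d-1}$ of side $\varepsilon$, whose derivatives of order $n$ are $O(\varepsilon^{-n})$. Fix a cube $B$ meeting $\mathcal A_0$, with center $a^\circ$. It suffices to prove that
\begin{equation}\label{local}
\int|\psi_BS_\Lambda|^2\,da\ll\varepsilon^d\gamma^u\Lambda^{2d}\log^{2d}\Lambda .
\end{equation}
Write $\psi_BS_\Lambda=\sum_HF_H$, where
\[
F_H(a)=\psi_B(a)\sum_\nu\psi_H(f_\nu(a))\,\eta(\mu_\nu(a)/\Lambda)\,e^{it\mu_\nu(a)} .
\]
We keep only the $O(\Lambda^C)$ cubes $H$ with $F_H\not\equiv0$. By Lemma \ref{lattice}, only $O(\Lambda^d)$ labels occur.

\medskip\noindent\emph{The size of $F_H$.} With a large constant $C_0$, put
\[
Z_H=\{\alpha\in\Pi(a^\circ):\operatorname{dist}(f_\alpha,H)\le C_0\varepsilon\}.
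\]
These sets have bounded overlap. Let $a\in B$ and $f_\nu(a)\in H$. The point $(a_1,\dots,a_{d-1})$ lies at distance $\gg1$ from the boundary of the convex set $\Pi(a)$. Moving from $\alpha^\nu$ towards this point, we find within distance $O(\varepsilon)$ of $\alpha^\nu$ a cube of side $\varepsilon$ contained in $\Pi(a^\circ)$. If $C_0$ is large enough, this cube lies in $Z_H$. So the points $\alpha^\nu$ in question occupy $O(\varepsilon^{1-d}|Z_H|)$ cubes of a grid of side $\varepsilon$. Corollary \ref{count} gives
\begin{equation}\label{FH}
\sup|F_H|\ll|Z_H|\,\Lambda^d\log^d\Lambda .
\end{equation}

\medskip\noindent\emph{The Fourier transform of $F_H$.} By Lemma \ref{tangent}, $\nabla(\psi_BS_\Lambda)\ll\Lambda^C$. Hence there is a $C_1=C_1(d)$ such that the frequencies $|g|>\Lambda^{C_1}$ contribute $O(\varepsilon^d)$ to the left side of \eqref{local}. Form $Z(g)$ with $a=a^\circ$. We claim that, for $0<|g|\le\Lambda^{C_1}$,
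\begin{equation}\label{claim}
\widehat F_H(g)\ \text{ is negligible unless }\ Z_H\subset Z(g).
\end{equation}

To prove this, write
\[
\widehat F_H(g)=\sum_\nu\int_{M_\nu}e^{i\varphi}\beta,
\]
where
\[
\varphi=t\Lambda m-g\cdot a,\qquad\beta=\psi_B(a)\psi_H(f)\eta(m)\,da_1\wedge\dots\wedge da_d .
\]
Suppose that $Z_H\not\subset Z(g)$, and let $N$ be large. We show that there is a vector field $X$, holomorphic on the complex $\varepsilon$-neighborhood of $\operatorname{supp}\beta$ and real at real points, which is within $O(\Lambda^{-N})$ of being tangent to each $M_\nu$ and satisfies
\begin{equation}\label{Xphi}
|X|\ll\gamma^{-3},\qquad|X\varphi|\gg\gamma^9\Lambda
\end{equation}
on this neighborhood.

If $|g|\le ct_0\Lambda$, let $X$ generate the dilations
\[
(a,m,f(s))\mapsto\big(ra,\ r^{-1/2}m,\ r^{d-1}f(s/r)\big).
\]
These preserve every $M_\nu$, and $X\varphi=-t\Lambda m/2-g\cdot a$ has modulus $\gg\Lambda$. If $|g|>ct_0\Lambda$, choose $\alpha^\circ\in Z_H\setminus Z(g)$. For some $j$ this point is $j$-regular and $|\Phi_j(g,\alpha^\circ)|>\gamma^9|g|$. On the neighborhood in question $|a-a^\circ|+|f-f_{\alpha^\circ}|\ll\varepsilon$. So the field of Proposition \ref{field} has the required properties, the term $t\Lambda Xm$ being $O(1)$.

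We now integrate by parts along $X$. Let $\mathcal L_X$ denote the Lie derivative, and define
\[
\beta_0=\beta,\qquad\beta_{n+1}=i\mathcal L_X\Big(\frac{\beta_n}{X\varphi}\Big),\qquad\Theta_n=\frac{e^{i\varphi}\beta_n}{iX\varphi}.
\]
Then
\[
e^{i\varphi}\beta_n=\mathcal L_X\Theta_n+e^{i\varphi}\beta_{n+1}.
\]
By \eqref{Xphi} and Cauchy's estimates, every derivative costs at most $\varepsilon^{-1}$, so every step gains a factor
\[
\gamma^{-3}\varepsilon^{-1}(\gamma^9\Lambda)^{-1}=\gamma .
\]
Thus $\beta_n\ll\gamma^n$ and $d\Theta_n\ll\Lambda^C$, with constants depending on $n$ and $N$. Cartan's formula and Stokes' theorem give
\[
\int_{M_\nu}\mathcal L_X\Theta_n=\int_{M_\nu}\iota_X\,d\Theta_n .
\]
The $(d+1)$-form $d\Theta_n$ vanishes on any $d+1$ vectors tangent to $M_\nu$. In the last integral we may therefore subtract from $X$ its tangential part, which leaves a vector of size $O(\Lambda^{-N})$. The relevant part of $M_\nu$ has volume $O(\Lambda^C)$ by Lemma \ref{tangent}. Altogether
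\[
\widehat F_H(g)\ll\Lambda^C(\gamma^n+\Lambda^{-N}),
\]
where $C$ is independent of $n$ and $N$. This proves \eqref{claim}.

\medskip\noindent\emph{Orthogonality.} By Lemma \ref{sublevel} and bounded overlap, the sets $Z_H$ contained in $Z(g)$ have measures adding up to $O(\gamma^u)$. So \eqref{claim} and the Cauchy--Schwarz inequality give, up to a negligible error,
\[
\Big|\sum_H\widehat F_H(g)\Big|^2\ll\gamma^u\sum_H\frac{|\widehat F_H(g)|^2}{|Z_H|}\qquad(0<|g|\le\Lambda^{C_1}).
\]
We integrate in $g$ and use Plancherel's theorem and \eqref{FH}. This yields
\[
\int|\psi_BS_\Lambda|^2\,da\ll\varepsilon^d+\gamma^u\varepsilon^d\Lambda^{2d}\log^{2d}\Lambda\sum_H|Z_H| .
\]
Since $\sum_H|Z_H|\ll1$, we obtain \eqref{local}.
\end{proof}

\appendix
\section{A WKB approximation}

The function $\chi$ used in Section \ref{deform} is, up to normalization, a truncation of the product of the two WKB solutions of $w''+Qw=0$. The construction is standard. We include it for the sake of uniformity in $\gamma$.

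\begin{lemma}\label{WKB}
In the setting of Proposition \ref{field} there is a function $\chi$, holomorphic on $\mathcal O\times\mathcal U$ and real at real points, which satisfies \eqref{chi}.
\end{lemma}

\begin{proof}
We start on the larger ring $\gamma/8<\operatorname{dist}(s,W)<7\gamma/8$. Its points are at distance $\gg\gamma$ from all $a_l^\circ$ and $\alpha_i^\circ$. Since $\alpha^\circ\in\Pi(a^\circ)$, a disk of a small fixed radius contains at most three of the $\alpha_i^\circ$ and at most one of the $a_l^\circ$. If the constant $c$ in the definition of $\mathcal U$ is small, it follows that
\begin{equation}\label{size}
\gamma^3\ll|f|\ll1,\qquad\gamma\ll|A|\ll1,\qquad Q_A\ll\gamma^{-2}
\end{equation}
on this ring, for all parameters in $\mathcal U$. The ring surrounds exactly two zeros of $fA$, so $\chi_0=(-A/f)^{1/2}$ has a single-valued branch on it. At real points $f/A<0$, so this branch is real there. Moreover $\gamma^{1/2}\ll|\chi_0|\ll\gamma^{-3/2}$.

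Put $K(\chi)=Q_A\chi^2+\frac12\chi\chi''-\frac14(\chi')^2$, and define
\[
\chi_{n+1}=\chi_0\big(1+4\mu^{-2}K(\chi_n)\big)^{1/2}.
\]
We carry out $O_N(1)$ steps, shrinking the ring by a small multiple of $\gamma$ each time so that it still contains $\mathcal O$. Let $h=\Lambda^{-2}\gamma^{-5}\le\Lambda^{-1}$. Cauchy's estimates and induction give
\[
\chi_n=\chi_0(1+O(h)),\qquad\chi_n-\chi_{n-1}\ll\gamma^{-3/2}h^n,
\]
and
\[
K(\chi_n)-K(\chi_{n-1})\ll\gamma^{-5}h^n .
\]
By \eqref{Q} and the recursion,
\[
Q\chi_n^2+\tfrac12\chi_n\chi_n''-\tfrac14(\chi_n')^2=-\tfrac14\mu^2+K(\chi_n)-K(\chi_{n-1}).
\]
The derivative of the left side with respect to $s$ is $\chi_n\mathcal D\chi_n$. Hence $\mathcal D\chi_n\ll\gamma^{-7}h^n$, and we may take $\chi=\chi_n$ with $n\ge N+1$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{Kuz} N. Kuznetsov, \emph{Asymptotic distribution of the eigenfrequencies of a plane membrane in the case when the variables can be separated}, Differ. Uravn. 2 (1966), 1385--1402.
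\end{thebibliography}

\end{document}
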